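\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conclusion}[thm]{Conclusion}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\row}{row}
\newcommand{\Fin}{\mathrm{Fin}}

\title{Adding arbitrary relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can all the relations that are not definable in a structure have something in common? We build a pseudofinite structure, in a finite language and with computable elementary diagram, in which every new relation defines finiteness. This structure therefore has a least proper expansion, and none of its proper expansions is pseudofinite. The least Turing degree of the theory of a proper expansion is exactly $\mathbf 0'$. In particular, the problem of Elgot and Rabin on maximal decidable structures has a computable solution.
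\end{abstract}

Call an expansion of a structure $M$ \emph{proper} if it has a relation that is not definable in $M$. In 1966, Elgot and Rabin \cite{ER} asked for an infinite structure that is \emph{maximal decidable}: its theory is decidable, and the theory of every proper expansion is undecidable. We study a more demanding question. Can one prescribe what a new relation has to define, whatever that relation is, and how undecidable it has to be? We construct an infinite pseudofinite structure $M$ in a finite relational language, with computable elementary diagram and with all elements $\emptyset$-definable, for which the answer is positive in two ways.

\smallskip
1) There is a unary predicate $\Fin$, not definable in $M$, which is definable in \emph{every} proper expansion of $M$. No proper expansion of $M$ is pseudofinite.

2) The halting problem is many-one reducible to the theory of every proper expansion of $M$, and $\Th(M,\Fin)$ has Turing degree exactly $\mathbf 0'$.
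\smallskip

Statement 1) involves no computability: it concerns all relations on $M$, of all arities. Statement 2) shows that $M$ is maximal decidable. The structure $M$ is a limit of power sets of finite words. The first section collects some easy facts that hold for all such limits, and the second builds the particular words that we need.

The earlier published results we know of on the question of Elgot and Rabin are partial, and mostly point the other way. Soprunov showed that a countable structure is not maximal decidable if it interprets a partial order in which every element has two incompatible elements below it \cite{Sop88}, or if it expands $(\mathbb N,<)$ \cite{Sop19}. B\`es and C\'egielski \cite{BC09} obtained the same conclusion from a condition on the Gaifman graph. B\`es and Rabinovich \cite{BR11,BR12} ruled out countable labelled linear orders for the monadic second-order version of the question. The closest positive result is in \cite{BC08}, where a structure with decidable theory is built, from a rich word, such that every expansion by a \emph{constant} is undecidable.

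Following Shelah and Simon \cite{SS}, we assemble a prime model from finite pieces with a tame limit. They choose the pieces so that they defeat all linear orders at once. Here the pieces have to defeat all relations at once. They use random graphs and a probabilistic estimate; we use words and pumping. The ideas taken from automata theory are credited where they appear.

\section{The easy case}

Let $\mathcal L=\{\subseteq,<,P\}$. To a nonempty word $w\in\{0,1\}^*$ we attach an $\mathcal L$-structure $M_w$. Its elements are the sets of positions of $w$, and $\subseteq$ is inclusion. The singletons are called \emph{points}. The relation $<$ is the natural order on points, and $P$ holds of the points that carry the letter $1$.

First-order logic on $M_w$ is monadic second-order logic on $w$. By the theorem of B\"uchi, Elgot and Trakhtenbrot (see \cite{Thomas}), a property of words with distinguished sets of positions is expressible in this logic if and only if it is regular, and both translations are effective.

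A \emph{name} is an $\mathcal L$-formula $\theta(x)$ whose variable ranges over points. We fix an effective enumeration $\theta_0,\theta_1,\dots$ of the names.

Throughout this section, $(w_t)_{t<\omega}$ is a sequence of nonempty words that \emph{converges}: every sentence has an eventually constant truth value in $M_{w_t}$. Let $T$ be the limit theory. It contains every sentence that is true of all nonempty finite words. Such theories are studied in \cite{Link}.

\begin{prop}\label{prime}
The theory $T$ has a model $M$ all of whose elements are $\emptyset$-definable. For each name $\theta$ there is a unique element $\theta(M)$ whose points are those satisfying $\theta$, and every element has this form. If $T$ is decidable, then $M$ has a computable elementary diagram.
\end{prop}
\begin{proof}
The following hold in each $M_w$, hence in each $N\models T$. An element is determined by its points. Every definable set of points is the set of points of an element. Every nonempty definable subset of $N$ has a lexicographically least member.

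By the last fact, the $\emptyset$-definable elements of $N$ pass the Tarski--Vaught test, so they form a model $M$. The element defined by $\psi(X)$ is named by $\exists X(\psi(X)\wedge x\subseteq X)$. Finally, $M$ can be presented as the set of names modulo equivalence in $T$.
\end{proof}

We identify an element of $M$ with its set of points. In the rest of this section, $M'$ is an expansion of $M$, and ``definable'' refers to $M'$ unless we say otherwise. By Proposition \ref{prime}, it does not matter whether parameters are allowed.

We say that $M'$ \emph{satisfies induction} if every definable set of points that contains the first point and is closed under successor contains all points. This holds for $M$ itself, and for every pseudofinite expansion of $M$.

A tuple $\bar a\in M^k$ can be viewed as a coloring of the points by $\Sigma=\{0,1\}^k$. Fix an order on $\Sigma$, and compare two tuples at the first point where their colors differ. This linearly orders $M^k$. Unions of tuples are taken coordinatewise, and $\bar a|p$ is obtained by intersecting each coordinate of $\bar a$ with $\{q:q\leq p\}$.

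\begin{lemma}\label{ind}
Assume that $M'$ satisfies induction.
\begin{enumerate}
\item Every definable set of points is an element of $M$. In particular, it has a least and a greatest point if it is nonempty.
\item Every nonempty definable $G\subseteq M^k$ has a least and a greatest member.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D$ be a definable set of points. As $M$ is closed under adding a point, induction on $p$ shows that $D\cap\{q:q\leq p\}$ is an element of $M$. Take for $p$ the last point.

For the second statement, we show by induction on $p$ that $\{\bar a|p:\bar a\in G\}$ has a least member. To pass from $p$ to its successor $q$, extend that member by the least color at $q$ that occurs among its extensions in $G$. The first point is handled in the same way, and so is the greatest member.
\end{proof}

Let $R\subseteq M^k$ and let $p$ be a point. For a tuple $\bar a$ of sets of points $\leq p$, put
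$$\row_p(\bar a)=\{\bar c:\ \bar c\text{ is a $k$-tuple of sets of points $>p$, and }\bar a\cup\bar c\in R\}.$$
These sets are the \emph{rows} of $R$ at $p$. We say that $R$ has \emph{finite width} if the number of rows at $p$ has a finite bound independent of $p$. The next proof is the Myhill--Nerode construction, with a transition table that varies with the position.

\begin{prop}\label{nerode}
If $M'$ satisfies induction, then every definable relation $R$ of finite width is definable in $M$.
\end{prop}
\begin{proof}
Assume that there are at most $n$ rows at each point. At each point, number the rows from $1$ according to the order of their least representatives.

If $q$ is the successor of $p$, then $\row_q(\bar a|q)$ is determined by $\row_p(\bar a|p)$ and the color of $\bar a$ at $q$. This dependence is a partial function $\delta_q:\{1,\dots,n\}\times\Sigma\to\{1,\dots,n\}$. If $q$ is the first point, we let $\delta_q(1,\gamma)$ be the number of the row of the color $\gamma$. There are finitely many such partial functions. For each of them, say $\delta$, the set $\{q:\delta_q=\delta\}$ is definable, so it is an element of $M$ by Lemma \ref{ind}.

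A \emph{run} on $\bar a$ is a partition of the points into elements $Q_1,\dots,Q_n$ of $M$ that follows the tables $\delta_q$ along $\bar a$, starting from the state $1$. Being a run on $\bar a$ is expressed by an $\mathcal L$-formula with the finitely many parameters just found. The sets
$$Q_i=\{p:\row_p(\bar a|p)\text{ has number }i\}$$
belong to $M$ and form a run, and by induction there is no other run. Now $\bar a\in R$ if and only if its row at the last point is nonempty. So $\bar a\in R$ if and only if some run on $\bar a$ ends with the number of a nonempty row, which is an $\mathcal L$-definable condition.
\end{proof}

\section{The example}

Let $K$ be the halting problem. For $M$ as above, $\Fin$ denotes the set of elements of $M$ that have finitely many points.

\begin{thm}\label{main}
There is a convergent sequence of words whose limit theory $T$ is decidable and whose model $M$ is infinite and has the following properties.
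\begin{enumerate}
\item The predicate $\Fin$ is not definable in $M$, and is definable in every proper expansion of $M$.
\item The theory of $(M,\Fin)$ has Turing degree $\mathbf 0'$, and $K$ is many-one reducible to it.
\end{enumerate}
\end{thm}

The points of $M$ will have order type $\omega+\omega^*$, so that induction can fail at one place only. The main task is to show that an expansion satisfying induction cannot be proper.

\subsection{The words}

Let $K_0\subseteq K_1\subseteq\cdots$ be a computable sequence of finite sets with union $K$. A \emph{block} is a word $0^j1$. Let $A_s$ be the set of concatenations of blocks $0^j1$ with $j\notin K_s$. It is a regular submonoid of $\{0,1\}^*$, and $A_{s+1}\subseteq A_s$.

By Proposition \ref{cong} in the appendix, we can compute congruences $\sim_s$ on $\{0,1\}^*$, of finite index $N_s$, and nonempty words $z_s\in A_s$, with the following properties. We write $\nu_s=N_s!$.
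\begin{enumerate}
\item[(C1)] The congruence $\sim_{s+1}$ refines $\sim_s$, and $A_s$ is a union of $\sim_s$-classes.
\item[(C2)] For $i\leq s$, whether a position of a word satisfies $\theta_i$ depends only on its letter and on the $\sim_s$-classes of the words to its left and to its right.
\item[(C3)] We have $z_sz_s\sim_s z_s$, and $(z_saz_s)^{\nu_s}\sim_s z_s$ for all $a\in A_s$.
\end{enumerate}
Let $Z_s$ be the $\sim_s$-class of $z_s$. It is contained in $A_s$ and is closed under concatenation.

We define words $x_s$ and $y_s$ such that $x_s$ ends with $z_s$ and $y_s$ begins with $z_s$, and we set $w_s=x_sy_s$. Start with $x_0=y_0=z_0$.

Assume that $x_s$ and $y_s$ are known. Let $m_1,\dots,m_r$ be the words of $Z_s$ of length less than $2N_s^2$. There is at least one, since every class contains a word of length less than $N_s$. Put
$$u_s=m_1^{k_1}\cdots m_r^{k_r},\qquad v_s=m_r^{l_r}\cdots m_1^{l_1},$$
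where the exponents are given by
$$k_i=1+\big|x_s\,m_1^{k_1}\cdots m_{i-1}^{k_{i-1}}\big|,\qquad l_i=1+\big|m_{i-1}^{l_{i-1}}\cdots m_1^{l_1}\,y_s\big|.$$
Let $g_s=z_sz_{s+1}z_{s+1}z_s$, and define
$$x_{s+1}=x_s\,u_s\,z_s\,z_{s+1},\qquad y_{s+1}=z_{s+1}\,z_s\,g_s^{\nu_s-1}\,v_s\,y_s.$$
Thus $x_s$ is a proper prefix of $x_{s+1}$, $y_s$ is a proper suffix of $y_{s+1}$, and $w_{s+1}=x_su_s\,g_s^{\nu_s}\,v_sy_s$.

We claim that for $t>s$,
\begin{equation}\label{shape}
w_t=x_s\,u_s\,m\,v_s\,y_s\quad\text{for some }m\in Z_s.
\end{equation}
For $s=t-1$ this is (C3). If it holds for $s+1$, then $w_t=x_{s+1}m'y_{s+1}$ with $m'\in Z_{s+1}$. So $m$ comes from $g_s^{\nu_s}$ by replacing a factor $z_{s+1}z_{s+1}$ with $z_{s+1}m'z_{s+1}$. These two factors are $\sim_{s+1}$-equivalent, hence $m\in Z_s$. The claim follows by downward induction on $s$.

For $m\in Z_s$ we have $x_sm\sim_s x_s$ and $my_s\sim_s y_s$. By (C2) and (\ref{shape}), if $i\leq s$, then the positions of $x_s$ and $y_s$ that satisfy $\theta_i$ are the same in all the words $w_t$ with $t\geq s$. A sentence can be regarded as a name with a dummy variable and evaluated at the first position. So the sequence $(w_t)$ converges, and we can compute a stage from which a given sentence is settled. Hence the limit theory $T$ is decidable. From now on, $M$ is the model given by Proposition \ref{prime}. It is infinite because $|w_t|$ tends to infinity.

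Given two names $\theta,\theta'$, the \emph{weight} of a set of positions is the number of its members satisfying $\theta$ minus the number satisfying $\theta'$. Assume that both names are among $\theta_0,\dots,\theta_s$. For $m\in Z_s$, let $\wt_s(m)$ be the weight of the factor $m$ in $x_smy_s$. By (C2), each copy of $m_i$ in $u_s$ or $v_s$ has weight $\wt_s(m_i)$ in every $w_t$ with $t>s$.

\begin{lemma}\label{pump}
In this situation, one of the following holds.
\begin{enumerate}
\item[(a)] The function $\wt_s$ vanishes on $Z_s$, and for $t>s$ every prefix of $w_t$ has weight at most $|w_s|+N_s^2$ in absolute value.
\item[(b)] Some $\wt_s(m_i)$ is nonzero. In every $w_t$ with $t>s$, the prefix ending with $m_i^{k_i}$ and the suffix beginning with $m_i^{l_i}$ have nonzero weights of the same sign as $\wt_s(m_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m\in Z_s$. The \emph{state} of a cut $m=m'm''$ is the pair formed by the $\sim_s$-classes of $m'$ and $m''$. Call \emph{loop} a factor of $m$ lying between two cuts with the same state. Deleting a loop leaves $m$ in $Z_s$. By (C2), it does not change which of the remaining positions of $x_smy_s$ satisfy $\theta$ or $\theta'$. So it decreases $\wt_s(m)$ by the weight of the loop.

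Assume that $\wt_s$ vanishes on $Z_s$. Then all loops have weight zero, so the weight of a prefix of $m$ depends only on the state of the corresponding cut. It takes at most $N_s^2$ values, starts at $0$, and moves by at most $1$ at each step. Its absolute value is therefore less than $N_s^2$. With (\ref{shape}), this gives (a).

Otherwise, let $m\in Z_s$ be a shortest word with $\wt_s(m)\neq0$. Suppose that $|m|\geq2N_s^2$. Then three cuts have the same state, so $m$ has two adjacent nonempty loops, of weights $\alpha$ and $\beta$ say. We may delete either one or both. By minimality, $\wt_s(m)=\alpha=\beta=\alpha+\beta$, so $\wt_s(m)=0$, a contradiction.

Hence $m$ is some $m_i$. The factor $m_i^{k_i}$ has weight $k_i\wt_s(m_i)$ and is preceded by only $k_i-1$ letters. The same holds for $m_i^{l_i}$ on the other side, and (b) follows.
\end{proof}

Let $\Gamma$ be the set of points of $M$ at finite distance from the first point, and $\Gamma^*$ the set of those at finite distance from the last point. Let $\rho_j(x)$ be the name saying that $x$ carries the letter $1$ and that the maximal run of zeros just before $x$ has length $j$.

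\begin{prop}\label{order}
Every point of $M$ is in $\Gamma$ or in $\Gamma^*$. Every infinite element of $M$ has infinitely many points in each of them. Furthermore, $\rho_j(M)$ is finite if and only if $j\in K$.
\end{prop}
\begin{proof}
Apply Lemma \ref{pump} to a name $\theta$ and the name $x\neq x$, for all large $s$. Weights now count the positions satisfying $\theta$. If (a) holds for some $s$, then in every later word all these positions lie in $x_s$ or $y_s$. So $\theta(M)$ is a finite subset of $\Gamma\cup\Gamma^*$. If (b) holds for all large $s$, then $u_s$ and $v_s$ contain such positions for all large $s$. So $\theta(M)$ has infinitely many points in $\Gamma$ and in $\Gamma^*$. Every element, and in particular every point, has a name. This proves the first two statements.

Now take $\theta=\rho_j$. The words $x_s$ are concatenations of blocks. If $j\in K_s$, then no word of $Z_s$ uses the block $0^j1$, so (a) holds for large $s$. If $j\notin K$, then $(z_s0^j1z_s)^{\nu_s}\in Z_s$ for all $s$, so (a) never holds.
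\end{proof}

\subsection{Expansions that satisfy induction}

This subsection is devoted to the next proposition.

\begin{prop}\label{rigid}
If an expansion $M'$ of $M$ satisfies induction, then every relation definable in $M'$ is definable in $M$.
\end{prop}

We fix such an $M'$, and ``definable'' again refers to $M'$. We first deal with functions on points, which is where the choice of the words matters. We then reduce arbitrary relations to such functions.

\subsubsection{Bounding crossings}

\begin{lemma}\label{cross}
Let $g$ be a definable partial function from points to points such that $g(b)>b$ on its domain. There is $h<\omega$ such that, for every point $p$, the set $\{g(b):b\leq p<g(b)\}$ has at most $h$ members.
\end{lemma}
\begin{proof}
Restricting $g$ to the least point of each of its fibers does not change these sets. So we may assume that $g$ is injective. By Lemma \ref{ind}, the domain and the range of $g$ are elements of $M$. Let $\theta$ and $\theta'$ be their names.

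Since $g$ is injective and moves points to the right, every finite initial segment of the points of $M$ has weight $\geq0$, and every finite final segment has weight $\leq0$. The prefix and the suffix in case (b) of Lemma \ref{pump} have the same weights in all later words, hence also in $M$. So (b) is impossible. By (a), there is $h$ such that all prefixes of all sufficiently late $w_t$ have weight in $[-h,h]$.

Let $\varepsilon(q)\in\{-1,0,1\}$ be the weight of $\{q\}$. Consider the following statement: the points can be partitioned into sets $H_{-h},\dots,H_h$ so that the first point $q_0$ is in $H_{\varepsilon(q_0)}$, and the successor $q$ of any $p\in H_j$ is in $H_{j+\varepsilon(q)}$. This is an $\mathcal L$-sentence, and it is true of $w_t$ for large $t$. So there are such sets in $M$.

We show by induction on $p$ that, if $p\in H_j$, there are exactly $j$ points $b$ with $b\leq p<g(b)$. This is a first-order statement, since $j$ has finitely many values. It holds at $q_0$, which is not in the range of $g$. When we pass from $p$ to its successor $q$, we gain one such $b$ if $q$ is in the domain of $g$, and we lose one if $q$ is in its range. So their number changes by $\varepsilon(q)$, as required.
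\end{proof}

\subsubsection{Bounding the width}

The next lemma lets us tell the members of a family apart by using at most one witness for each index.

\begin{lemma}\label{sep}
Let $X$ be either the set of points or $M^k$. Let $B$ be a definable set of points and $(S_b)_{b\in B}$ a definable family of subsets of $X$. There is a partial function $\sigma:B\to\bigcup_{b\in B}S_b$ such that any two distinct sets of the family differ on the range of $\sigma$. It is definable uniformly in the parameters defining $B$ and the family.
\end{lemma}
\begin{proof}
When $S_b\neq S_{b'}$, let $d(b,b')$ be the least member of their symmetric difference. Let $\sigma(b)$ be the greatest of the $d(b,b')$ with $b'<b$, if there are any. These extrema exist by Lemma \ref{ind}.

We show that every $x=d(b,b')$ is a value of $\sigma$. Let $B_x$ be the set of $c\in B$ such that $S_c$ agrees with $S_b$ strictly below $x$. It contains $b$ and $b'$. Let $b_0$ be its least point, and let $b_1$ be the least point of $B_x$ such that $S_{b_1}$ disagrees with $S_{b_0}$ at $x$. Then $b_0<b_1$ and $d(b_1,b_0)=x$. If $c<b_1$ and $d(b_1,c)>x$, then $c\in B_x$ and $S_c$ disagrees with $S_{b_0}$ at $x$, against the choice of $b_1$. Hence $\sigma(b_1)=x$.
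\end{proof}

In particular, if $\sigma$ takes $n$ values, then the family has at most $2^n$ distinct members.

\begin{lemma}\label{fiber}
Let $\pi$ be a definable partial function from points to points with $\pi(b)\geq b$. Let $(S_b)$ be a definable family indexed by the domain of $\pi$, where each $S_b$ is a set of $k$-tuples of sets of points $>\pi(b)$. There is $n<\omega$ such that $S_b$ takes at most $n$ values on each fiber of $\pi$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{sep} in each fiber of $\pi$. By uniformity, we obtain a single definable partial function $\sigma=(\sigma_1,\dots,\sigma_k)$, where each $\sigma_i(b)$ is a set of points $>\pi(b)$. For each $i$, apply the lemma again in each fiber, this time to the sets $\sigma_i(b)$. We obtain a definable partial function $g_i$ from points to points with $g_i(b)>\pi(b)\geq b$.

Let $h$ be a bound given by Lemma \ref{cross} for all of $g_1,\dots,g_k$. If $\pi(b)=p$ and $g_i(b)$ is defined, then $b\leq p<g_i(b)$. So on a fiber of $\pi$, each $g_i$ takes at most $h$ values. It follows that each $\sigma_i$ takes at most $2^h$ values there, that $\sigma$ takes at most $2^{kh}$, and that $S_b$ takes at most $2^{2^{kh}}$.
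\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $R\subseteq M^k$ be definable. By Proposition \ref{nerode}, it is enough to show that $R$ has finite width.

For a point $p$, let $L_p$ be the set of least representatives of the rows at $p$. Let $W_p$ be the set of points $b$ such that two members of $L_p$ have their first difference at $b$. These points are $\leq p$. A member of $L_p$ is determined by its colors on $W_p$, so it suffices to bound $|W_p|$ independently of $p$.

If $b$ belongs to some $W_q$, let $\pi(b)$ be the greatest such $q$. Let $(\bar a_b,\bar a'_b)\in M^{2k}$ be the least pair of members of $L_{\pi(b)}$ whose first difference is at $b$. Put
$$S_b=\row_{\pi(b)}(\bar a_b),\qquad S'_b=\row_{\pi(b)}(\bar a'_b).$$
Within a fiber of $\pi$, the pair $(S_b,S'_b)$ determines $(\bar a_b,\bar a'_b)$, and therefore determines $b$. By Lemma \ref{fiber}, applied to both families, there is $n<\omega$ such that every fiber of $\pi$ has at most $n$ points.

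Let $h$ be given by Lemma \ref{cross} for the restriction of $\pi$ to $\{b:\pi(b)>b\}$. If $b\in W_p$, then $b\leq p\leq\pi(b)$. So $\pi$ takes at most $h+1$ values on $W_p$, and $|W_p|\leq n(h+1)$.
\end{proof}

\subsection{The least expansion}

We can now prove the first part of Theorem \ref{main}.

The predicates $\Gamma$ and $\Fin$ are interdefinable over $M$. Indeed, a point $p$ is in $\Gamma$ if and only if $\{q:q\leq p\}$ is finite. Conversely, by Proposition \ref{order}, an element $X$ is finite if and only if $X\cap\Gamma$ is bounded by a point of $\Gamma$. As $\Gamma$ violates induction, $\Fin$ is not definable in $M$.

Let $M'$ be a proper expansion of $M$. By Proposition \ref{rigid}, it defines a set $D$ of points that violates induction. The set $\{p:\text{all }q\leq p\text{ are in }D\}$ is an initial segment which contains the first point, is closed under successor, and does not contain the last point. The points have order type $\omega+\omega^*$, so this set is $\Gamma$. Hence $M'$ defines $\Fin$.

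We turn to the second part. By Proposition \ref{order}, $K$ is many-one reducible to $\Th(M,\Fin)$. It remains to decide this theory with the oracle $K$. We adapt B\"uchi's proof of the decidability of the monadic theory of $\omega$ \cite{Buchi}. It needs a form of Ramsey's theorem inside $M$, which we deduce from the factorization theorem of Imre Simon \cite{ISimon}, in the formulation of Colcombet \cite{Colc}.

\begin{thm}\label{split}
For every finite monoid $S$ there is an integer $n$ with the following property. Let $H$ be a finite linear order, and let elements $\eta(p,q)\in S$ be given for $p<q$ in $H$, with $\eta(p,q)\eta(q,r)=\eta(p,r)$. Then one can assign levels in $\{1,\dots,n\}$ to the points of $H$ so that the following holds. If the points of $G\subseteq H$ all have the same level, and no point of higher level lies between two of them, then $\eta(p,q)$ is the same idempotent for all $p<q$ in $G$.
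\end{thm}

Let $\eta$ be a morphism from the words over $\{0,1\}^{1+k}$ to a finite monoid $S$. Given $\bar X\in M^k$, label each point by its letter and its color. For each $c\in S$, there is an $\mathcal L$-formula which, in finite words, says that a given segment has image $c$ under $\eta$. We use these formulas to define the images of segments in $M$. As in finite words, each segment has one image, and the images of adjacent segments multiply.

An infinite $H\in M$ is \emph{homogeneous of type $(a,e,c)$} for $\bar X$ and $\eta$ if the following hold:
\begin{itemize}
\item $e$ is idempotent, and every segment $(p,q]$ with $p<q$ in $H$ has image $e$;
\item the points $\leq\min H$ form a segment of image $a$, and the points $>\max H$ form a segment of image $c$.
\end{itemize}

\begin{lemma}\label{ramsey}
For all $\bar X$ and $\eta$, every infinite $H\in M$ contains an infinite homogeneous element of $M$.
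\end{lemma}
\begin{proof}
For fixed $\eta$, Theorem \ref{split} gives an $\mathcal L$-sentence true of all finite words. So $H$ has a partition into levels that are elements of $M$. Take the highest level that is infinite. Only finitely many points have a higher level, so some interval $[p,q]$ with $p\in\Gamma$ and $q\in\Gamma^*$ avoids all of them. This interval contains all but finitely many points of $M$. Its intersection with the chosen level is infinite and homogeneous.
\end{proof}

\begin{lemma}\label{types}
From a formula $\phi(\bar X)$ of $\mathcal L\cup\{\Fin\}$ one can compute a morphism $\eta$ and a set $F$ of triples with the following property. Whenever $H$ is homogeneous of type $\tau$ for $\bar X$ and $\eta$, we have $(M,\Fin)\models\phi(\bar X)$ if and only if $\tau\in F$.
\end{lemma}
\begin{proof}
We argue by induction on $\phi$. An atomic $\mathcal L$-formula defines a regular language. If $\eta$ recognizes that language, the truth of the formula is determined by $aec$.

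For $\Fin(X_i)$, let $\eta$ record whether a segment meets $X_i$. If $e$ records that it does, then $X_i$ meets infinitely many disjoint segments. If not, then $X_i$ lies in the two end segments, and these are finite because $\min H\in\Gamma$ and $\max H\in\Gamma^*$.

For a negation, replace $F$ by its complement. For a conjunction, take the product of the two morphisms.

Finally, let $\eta$ and $F$ be given for $\phi(\bar X,Y)$. For a word $u$ over $\{0,1\}^{1+k}$, let $\eta'(u)$ be the set of images under $\eta$ of all the words obtained by adding a last coordinate to the letters of $u$. This is a morphism to the monoid of subsets of $S$. Let $H$ be homogeneous of type $(A,E,C)$ for $\bar X$ and $\eta'$. Let $H_0$ be $H$ without its two end points; it has type $(AE,E,EC)$. We show that $\exists Y\phi(\bar X,Y)$ holds if and only if there is $(a,e,c)\in F$ with $e$ idempotent, $a\in AE$, $e\in E$ and $c\in EC$.

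If $\phi(\bar X,Y)$ holds, Lemma \ref{ramsey} gives a subset of $H_0$ that is homogeneous for $(\bar X,Y)$ and $\eta$. Its type is such a triple. Conversely, let such a triple be given. In a finite word, we could choose $Y$ separately on the successive segments cut out by $H_0$, so that their images are $a,e,\dots,e,c$. This possibility is expressed by a sentence of $T$. So there is $Y\in M$ for which $H_0$ has type $(a,e,c)$, and then $\phi(\bar X,Y)$ holds.
\end{proof}

Given a sentence $\phi$, compute $\eta$ and $F$ as in Lemma \ref{types}. An element $\theta(M)$ is finite if and only if, for some $n$, $T$ says that $\theta$ holds of at most $n$ points. So $K$ decides whether $\theta(M)$ is infinite. If it is, $T$ decides whether it is homogeneous, and of which type. Search for a name of a homogeneous element, which exists by Lemma \ref{ramsey}, and check whether its type is in $F$. This decides $\phi$, and the proof of Theorem \ref{main} is complete.

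\begin{conclusion}
There is an infinite structure $M$ in a finite relational language, with computable elementary diagram and all elements $\emptyset$-definable, such that:
\begin{enumerate}
\item up to interdefinability, $M$ has a least proper expansion;
\item $M$ is pseudofinite, and no proper expansion of $M$ is pseudofinite;
\item the least degree of the theory of a proper expansion of $M$ is $\mathbf 0'$, so $M$ is maximal decidable.
\end{enumerate}
\end{conclusion}
\begin{proof}
The first item is part of Theorem \ref{main}. For the second, $M$ is a model of a limit of theories of finite structures, and Proposition \ref{rigid} applies to any pseudofinite expansion. For the third, a definition of $\Fin$ in a proper expansion $M'$ gives a many-one reduction of $\Th(M,\Fin)$ to $\Th(M')$.
\end{proof}

\begin{rem}
The expansion $(M,\Fin)$ does not interpret $(\mathbb N,+,\times)$, since its theory is computable from $K$. We do not know whether some other structure with a decidable theory can force all its proper expansions above $\mathbf 0''$. Nor do we settle the two variants of the question of Elgot and Rabin discussed in \cite{BR11}: the one for full monadic second-order logic, and the first-order one for labelled linear orders.
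\end{rem}

\appendix
\section{Appendix: congruences and idempotents}

The next proposition is standard material on finite automata and finite monoids. We give the proof in order to make its effectivity plain.

\begin{prop}\label{cong}
One can compute, uniformly in $s$, congruences $\sim_s$ of finite index and nonempty words $z_s\in A_s$ satisfying (C1), (C2) and (C3).
\end{prop}
\begin{proof}
For a name $\theta_i$, consider the words in which exactly one letter is marked, at a position satisfying $\theta_i$. They form a regular language, and we can compute a deterministic automaton for it. We can also compute one for each $A_j$. Put $u\sim_s v$ if $u$ and $v$ induce the same map on the states of each of the automata for $\theta_0,\dots,\theta_s$ and $A_0,\dots,A_s$. This is a congruence of finite index, and it satisfies (C1) and (C2).

Let $S$ be the image of $A_s$ in the quotient monoid. It is a submonoid with at most $N_s$ elements, and it can be computed because $A_s$ is regular. The power $a^{\nu_s}$ is idempotent for every $a\in S$. Order the idempotents of $S$ by $f\leq e$ if $ef=fe=f$, and choose a minimal one, $e$. For $a\in S$, the element $(eae)^{\nu_s}$ is an idempotent below $e$, so it equals $e$.

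Thus (C3) holds for any word of $A_s$ in the class $e$. If $z$ is such a word and $a\in A_s$ is a block, then $z_s=(zaz)^{\nu_s}$ is a nonempty one.
\end{proof}

\end{document}
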